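\documentclass[11pt]{amsart}
\usepackage{fullpage,hyperref,enumitem}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\Wt}{Wt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\thk}{thickness}
\DeclareMathOperator{\wid}{width}
\newcommand{\ph}{\varphi}
\newcommand{\epsi}{\varepsilon}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
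\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}
\title{Quantitative nullhomotopy beyond two stages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Chambers, Manin and Weinberger showed that if the minimal model of a simply
  connected finite complex $Y$ has two stages, then nullhomotopic $L$-Lipschitz
  maps to $Y$ have nullhomotopies of thickness $O(L)$ and width $O(L^2)$.  They
  conjectured that $q$ stages give width $O(L^q)$.  We show that this is false
  for every $q \geq 3$.  In fact, for maps from $S^n$ to three-stage targets,
  the exponent can grow linearly in $n$.

  We also prove an upper bound which needs no hypothesis on the minimal model.
  For every domain of dimension $n \geq 3$ and every simply connected finite
  target, there are nullhomotopies of thickness $O(L^{1+\epsi})$ and width
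  $O(L^{n-2+\epsi})$.  The exponents $1$ and $n-2$ are optimal.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Sullivan's minimal model builds a simply connected space, up to torsion, in
stages, each attached to the earlier ones by polynomial equations.  To contract
a map into such a space one solves these equations in turn, and every stage
calls for one more antiderivative.  It is natural to expect that the number of
stages measures the geometric cost of the contraction.  In this paper we
determine how far this is true.

Following Gromov \cite{Gro}, we measure the cost by Lipschitz constants.
Throughout, $X$ and $Y$ are finite connected complexes with piecewise linear
metrics, and $Y$ is simply connected.  The \emph{thickness} and \emph{width} of
a homotopy $X \times [0,1] \to Y$ are its Lipschitz constants in the first and
second variable, respectively.  The \emph{depth of $Y$ through dimension $n$} is
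the least $q$ for which the generators of degree $\leq n$ of its minimal model
admit a filtration $0=V_0 \subset \cdots \subset V_q$ with
$dV_i \subset \Lambda V_{i-1}$.  Chambers, Manin and Weinberger proposed the
following.

\begin{conj}[{\cite[Conjecture 3]{CMW}}]
  If $\dim X=n$ and $Y$ has depth $q$ through dimension $n$, then nullhomotopic
  $L$-Lipschitz maps $X \to Y$ have nullhomotopies of thickness $O(L)$ and width
  $O(L^q)$.
\end{conj}

The cases $q=0$ and $q=1$ are in \cite{FW} and \cite{CDMW}, and the case $q=2$
is the main theorem of \cite{CMW}.  Manin \cite[Theorems A and 5.6]{Man} then
obtained bounds of the conjectured form, with exponent at most $n-1$, for all
targets with positive weights.  For arbitrary $Y$ he obtained bounded width, but
with thickness $O(L^2)$.  For formal targets, linear or nearly linear
nullhomotopies were constructed in \cite{Ber,BM,BGM}.  Nilpotent targets are
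treated in \cite{Han}, and families of maps in \cite{BMW}.  The linear and
nearly linear thickness bounds in these papers rely on scaling automorphisms of
the minimal model, which need not exist once $q \geq 3$.

Our main theorem is that the conjecture fails at this point, and that no other
function of $q$ can serve as the exponent.

\begin{thm} \label{thm:lower}
  Let $k \geq 1$ and $n \geq 40k+100$ be integers.  There are a simply connected
  finite complex $Y$, of depth at most $3$ through dimension $n$, and a constant
  $c>0$ with the following property.  For every large $L$, there is a
  nullhomotopic $L$-Lipschitz map $S^n \to Y$ all of whose nullhomotopies $F$
  satisfy
  \[\thk(F)^n \cdot \wid(F) \geq cL^{n+k}.\]
  In particular, thickness $O(L)$ forces width $\Omega(L^k)$.
\end{thm}

Taking products gives counterexamples of every depth $q \geq 3$, so the
conjecture holds exactly for $q \leq 2$.  For general targets the exponent must
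therefore involve the dimension.  Our second theorem finds the best such
exponent.

\begin{thm} \label{thm:upper}
  Let $X$ have dimension $n \geq 3$ and let $Y$ be any simply connected finite
  complex.  For every $\epsi>0$ there is a constant $C(X,Y,\epsi)$ such that
  every nullhomotopic $L$-Lipschitz map $X \to Y$ has a nullhomotopy of
  thickness $C(L+1)^{1+\epsi}$ and width $C(L+1)^{n-2+\epsi}$.
\end{thm}

To compare the two results, let $e(q,n)$ be the infimum of those $p \geq 0$ for
which thickness $O(L^{1+\epsi})$ and width $O(L^p)$ can be achieved for every
$\epsi>0$, every $n$-dimensional $X$, and every $Y$ of depth at most $q$ through
dimension $n$.  By \cite{CMW}, $e(2,n) \leq 2$ for all $n$.  In contrast:

\begin{cor} \label{cor:exponent}
  For all $q \geq 3$ and $n \geq 3$, we have $n/40-4 \leq e(q,n) \leq n-2$.
\end{cor}

\subsection{The role of weights}
Manin's shadowing principle turns a homomorphism $\ph$ from a model of $Y$ to
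differential forms into an $O(L)$-Lipschitz map, provided that
$\|\ph(v)\| \leq L^{\deg v}$ for all generators $v$.  In the filtered model of
Halperin and Stasheff, each generator also has a weight $w(v) \geq \deg v$.  We
show that the weaker bound $\|\ph(v)\| \leq L^{w(v)}$ suffices, at the cost of a
factor $L^\epsi$.  The reason is that, after rescaling, the filtered model is a
small perturbation of a formal one, to which the results of Berdnikov, Guth and
Manin \cite{BGM} apply.  Both theorems then become questions about weights.

For Theorem \ref{thm:lower} we need a decomposable cocycle in a three-stage
algebra which cannot be written as a decomposable cocycle of small weight.  We
take the trace of a cyclic word in generic matrices, using the relation between
matrices and cyclic homology found in \cite{LQ,Tsy,Goo2}.  The weight of such a
trace is large if its cyclic homology class survives many applications of
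Connes' periodicity operator $S$.  By a theorem of Goodwillie \cite{Goo}, $S$
vanishes in the presence of positive weights, so this obstruction does not arise
in the earlier cases.

The number three comes from a count.  We construct a class $\gamma$ with
$S^J\gamma \neq 0$ which is represented by words of about $3J$ letters.  Pushing
such a class into a $q$-stage algebra uses up about $3J/(q+1)$ applications of
$S$.  When $q=2$ none are left over, but when $q=3$ a quarter of them remain.

\subsection{Optimality}
A homotopy is at least as thick as its initial map.  The examples of
\cite[\S7.1]{CMW} are maps from $S^n$ whose nullhomotopies satisfy
$\thk^n \cdot \wid=\Omega(L^{2n-2})$.  Thus neither exponent in Theorem
\ref{thm:upper} can be lowered.  Our proof does not remove the $\epsi$.

Corollary \ref{cor:exponent} shows that linear growth in $n$ is the worst that
can happen in Theorem \ref{thm:lower}.  We have not tried to optimize the
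constant $40$, and we do not know the least dimension in which the conjecture
fails.

\subsection{Outline of the paper}
Section 2 collects the results we use about forms and models.  In section 3 we
show how to pass from weighted bounds to Lipschitz bounds, and section 4 applies
this to prove Theorem \ref{thm:upper}.  Section 5, which is purely algebraic,
constructs the cyclic homology class.  In section 6 we turn it into a space and
prove Theorem \ref{thm:lower}.

\section{Preliminaries}

\subsection{Forms and homomorphisms}
We write $I=[0,1]$ and divide domains into unit cubes; every finite simplicial
complex is bilipschitz to such a cubical complex.  We denote by $\Omega^*(X)$
Whitney's flat forms, that is, bounded forms with bounded differential.  These
compute real cohomology, pull back along Lipschitz maps, and can be integrated
along the fibers of $X \times I \to X$; see \cite[\S2]{BM}.  We write
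$\|\omega\|$ for the $L^\infty$ norm and $\|\omega\|_\flat=\|\omega\|+\|d\omega\|$.

The usual proof of de Rham's theorem gives a $\flat$-bounded chain homotopy
equivalence between $\Omega^*(X)$ and the cellular cochains.  Hence there is a
splitting with bounded projections
\[\Omega^*(X)=H \oplus d\Omega^*(X) \oplus E,\]
where $H$ is a finite-dimensional space of closed forms and
$d:E \to d\Omega^*(X)$ has a bounded inverse $h$.  We extend $h$ by zero on
$H \oplus E$.

Our Sullivan algebras are rational, of finite type, and generated in degrees
$\geq 2$.  Each comes with a fixed ordered basis of generators, such that $dv$
involves only generators preceding $v$.  A \emph{homomorphism on $X$} is a
homomorphism of differential graded algebras (DGAs) to $\Omega^*(X)$, and a
\emph{homotopy} is a homomorphism on $X \times I$.  We write $0$ for the
homomorphism which kills all generators.  The \emph{dilatation} of $\ph$ is
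\[\Dil(\ph)=\max_v \|\ph(v)\|^{1/\deg v}.\]

Every Sullivan algebra splits as $\cM \otimes \Lambda(U \oplus dU)$ with $\cM$
minimal \cite[Theorem 14.9]{FHT}.  A homomorphism from it consists of a
homomorphism from $\cM$ and an arbitrary graded linear map from $U$.  Its
homotopy class depends only on the former.

Given a homomorphism $\ph$ on $X$ and forms $\eta(v)$ of degree $\deg v-1$, the
inductive formula
\begin{equation} \label{eq:flow}
  \Phi(v)=\ph(v)+d(u\,\eta(v))+{\textstyle\int_0^u}\Phi(dv), \qquad u \in I,
\end{equation}
defines the unique homotopy which starts at $\ph$ and has $du$-components
$\eta(v)$.  The choice
\begin{equation} \label{eq:straight}
  \eta(v)=-h\left(\ph(v)+{\textstyle\int_0^1}\Phi(dv)\right)
\end{equation}
makes the endpoint $\bar\ph$ send generators into $H \oplus E$.  This is the
familiar Kuranishi gauge fixing, and we call $\bar\ph$ the \emph{straightening}
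of $\ph$.  Since $\bar\ph(v) \in H+h\bar\ph(dv)$, the forms $\bar\ph(v)$ lie in a
finite-dimensional space which does not depend on $\ph$.  Moreover, $\eta$,
$\Phi$ and $\bar\ph$ are polynomial in $\ph$.

\begin{lem} \label{lem:loop}
  Let $\cM=\Lambda V$ be minimal.
  \begin{enumerate}[label=(\alph*),leftmargin=2em]
  \item Every homotopy $\Phi:\cM \to \Omega^*(X \times I)$ from $0$ to $0$ is
    homotopic rel ends to one of the form $v \mapsto du \wedge a(v)$ with
    $a(v) \in H$.  In particular, $\int_0^1\Phi(Q)$ is exact for every
    decomposable cocycle $Q$.
  \item A homomorphism from $\cM$ is nullhomotopic if and only if its
    straightening is $0$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Part (a) is the lifting lemma for Sullivan algebras, applied to the
  quasi-isomorphism
  \[\RR \oplus (du \wedge H) \to
  \RR \oplus \Omega^*(X \times I,X \times \partial I).\]
  For (b), let $\Phi$ be a nullhomotopy of $\bar\ph$ and suppose that $\bar\ph$
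  kills $V^{<j}$.  For $v \in V^j$, the form $\bar\ph(v)$ lies in $H$ and is
  cohomologous to $-\int_0^1\Phi(dv)$.  This is exact by (a) applied to
  $\Lambda V^{<j}$, so $\bar\ph(v)=0$.
\end{proof}

On $S^k$, a straightened homomorphism from $\cM$ kills $V^{<k}$ and sends $V^k$
to multiples of the volume form.  This gives the usual identification of
homotopy classes with $\Hom(V^k,\RR)$, and shows that bounded homomorphisms have
bounded classes.

\subsection{Two geometric results}
Fix a minimal model $m_Y:\cM_Y \to \Omega^*(Y)$.  The following is
\cite[Theorem 4.1]{Man}, applied to a subdivision at scale $1/L$; for its use
with flat forms, see \cite{BM}.

\begin{thm}[Shadowing principle] \label{thm:shadow}
  Let $(X,A)$ be a cubical pair of dimension at most $m$, and let $L \geq 1$.
  Let $g:X \to Y$ be a Lipschitz map which is $L$-Lipschitz on $A$.  Suppose
  that $\ph:\cM_Y \to \Omega^*(X)$ is homotopic to $g^*m_Y$ rel $A$ and that
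  $\Dil(\ph) \leq L$.  Then $g$ is homotopic rel $A$ to a $CL$-Lipschitz map $f$
  such that $f^*m_Y$ is joined to $\ph$ by a homotopy of dilatation at most
  $CL$.  Here $C$ depends only on $m$ and $Y$.
\end{thm}

\begin{thm}[{\cite[Theorem B]{BGM}}] \label{thm:formal}
  If $Y$ is formal, $\epsi>0$ and $L \geq 1$, then nullhomotopic $L$-Lipschitz
  maps $X \to Y$ have $C(X,Y,\epsi)L^{1+\epsi}$-Lipschitz nullhomotopies.
\end{thm}

The loss in \cite{BGM} is only a power of $\log L$.  The result is stated there
for compact manifolds with boundary, and every finite complex is Lipschitz
homotopy equivalent to one.

\subsection{Weighted algebras}
\begin{defn}
  A \emph{weighted algebra} is a Sullivan algebra $(\Lambda W,D)$ whose
  generators have integer weights $w(v) \geq \deg v$, extended additively to
  monomials, such that
  \[D=d_0+d_1+d_2+\cdots\]
  with $d_i$ lowering weight by $i$.  We call $\ell=w-\deg$ the \emph{lower
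  degree}; it is strictly decreased by $D$.  The algebra is \emph{pure through
  degree $m$} if $H^j(\Lambda W,d_0)$ is concentrated in lower degree $0$ for
  $j \leq m$.  The \emph{weighted norm} of a homomorphism is
  \[\Wt(\ph)=\max_v \|\ph(v)\|^{1/w(v)}.\]
\end{defn}

For $L \geq 1$, the bound $\Dil(\ph) \leq L$ implies $\Wt(\ph) \leq L$.  Halperin
and Stasheff \cite[\S\S3--4]{HS} showed that every $Y$ has a weighted model,
pure in all degrees, in which $(\Lambda W,d_0)$ is the minimal model of
$H^*(Y;\QQ)$.

Put $D_t=\sum t^id_i$ and $\rho_\lambda(v)=\lambda^{w(v)}v$.  A
\emph{$D_t$-homomorphism} is a homomorphism from $(\Lambda W \otimes \RR,D_t)$.
If $\ph$ is a $D_t$-homomorphism, then $\ph\rho_\lambda$ is a
$D_{\lambda t}$-homomorphism and $\Wt(\ph\rho_\lambda)=\lambda\Wt(\ph)$.  On
contractible domains we can also change $t$ by perturbation.

\begin{lem} \label{lem:perturb}
  Let $A$ be a Lipschitz strong deformation retract of $Z$, and let
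  $s,t,\xi \in [0,1]$ with $|s-t| \leq \xi$.  Let $\psi$ be a $D_s$-homomorphism
  on $Z$ with $\Wt(\psi) \leq R$, and let $\ph$ be a $D_t$-homomorphism on $A$
  with $\|\ph(v)-\psi(v)|_A\| \leq \xi$ for all $v$.  Then $\ph$ extends to a
  $D_t$-homomorphism on $Z$ with $\|\ph(v)-\psi(v)\| \leq C(R,Z,A)\xi$.
\end{lem}
\begin{proof}
  Let $r$ be the retraction.  Integrating along the deformation gives a bounded
  operator $\kappa$, whose values vanish on $A$, with $d\kappa+\kappa d=1-r^*$.
  Define inductively
  \[\ph(v)=\psi(v)+r^*\bigl((\ph(v)-\psi(v))|_A\bigr)+\kappa\gamma,
  \qquad \gamma=\ph(D_tv)-\psi(D_sv).\]
  By induction $\gamma$ is closed and of size $O(\xi)$.  Hence
  $d\ph(v)=\psi(D_sv)+\gamma=\ph(D_tv)$, and the estimate follows.
\end{proof}

\section{Descending through scales}

In this section $(\Lambda W,D)$ is a weighted algebra which is pure through
degree $m+3$.

\begin{thm} \label{thm:compress}
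  For every $\epsi>0$ there is a constant $C=C(\Lambda W,m,\epsi)$ with the
  following property.  Let $(X,A)$ be a cubical pair of dimension at most $m$,
  let $L \geq 1$, and let $\ph$ be a homomorphism on $X$ with $\Wt(\ph) \leq L$
  and $\Dil(\ph|_A) \leq L$.  Then $\ph$ is homotopic rel $A$ to a homomorphism
  of dilatation at most $CL^{1+\epsi}$.
\end{thm}

As in \cite{Ber,BM,BGM}, we pass through a geometric sequence of scales.  A
single step is supplied by the next lemma.

\begin{lem} \label{lem:step}
  Let $k \leq m$ and $\delta>0$.  There is a constant $C$ such that for every
  $K \geq 1$ there is a $t_0 \in (0,1]$ with the following property.  Let
  $0 \leq t \leq t_0$, let $(X,A)$ be a cubical pair of dimension at most $k$,
  and let $\ph$ be a $D_t$-homomorphism on $X$ with $\Wt(\ph) \leq K$ and
  $\Dil(\ph|_A) \leq K$.  Then there is a homotopy rel $A$, of weighted norm at
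  most $CK^{1+\delta}$, from $\ph$ to a homomorphism of dilatation at most
  $CK^{1+\delta}$.
\end{lem}
\begin{proof}
  We write $K^{1+}$ for a bound of the form $C_\delta K^{1+\delta}$ in which
  $\delta>0$ can be prescribed.  Such bounds can be composed finitely many
  times.  We use induction on $k$.  For $k \leq 1$, every homomorphism is $0$.

  Let $k \geq 2$.  Apply the inductive hypothesis on the $(k-1)$-skeleton.
  Extend the resulting homotopy by a constant homotopy over $A$, and over each
  remaining $k$-cube by pulling back along a Lipschitz retraction of
  $I^k \times I$ onto the open box
  \[\Pi=I^k \times \{0\} \cup \partial I^k \times I.\]
  The result has weighted norm at most $K^{1+}$, and dilatation at most $K^{1+}$
  on $A \cup X^{(k-1)}$.  So it suffices to treat $(X,A)=(I^k,\partial I^k)$.

  We first prove two facts about $d_0$-homomorphisms.  By purity, projection to
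  lower degree $0$ gives a DGA map from $(\Lambda W,d_0)$ to its cohomology
  truncated above degree $m+3$.  It induces an isomorphism on cohomology through
  that degree.  Let $Y_0$ be a formal simply connected finite cubical complex
  with this truncated cohomology ring.  Split
  $(\Lambda W,d_0)=\Lambda V \otimes \Lambda(U \oplus d_0U)$ compatibly with
  weights.  Then $\Lambda V$ is the minimal model of $Y_0$ through degree $m+2$.
  Generators of higher degree play no role, since our spaces have dimension at
  most $m+1$.

  \smallskip
  \emph{(i) For $j \leq k$ and $K \geq 1$, a nullhomotopic $d_0$-homomorphism on
  $S^j$ of dilatation at most $K$ extends over the ball with dilatation at most
  $K^{1+}$.}

  On $\Lambda V$, use Theorem \ref{thm:shadow} to pass across a collar to a
  nullhomotopic $CK$-Lipschitz map to $Y_0$, and fill this map using Theorem
  \ref{thm:formal}.  On $U$, extend by a cutoff function.

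  \smallskip
  \emph{(ii) Suppose that for each $w$, the weight $w$ component of
  $\alpha \in \Hom(V^k,\RR)=\pi_k(Y_0) \otimes \RR$ has norm at most $K^w$.  Then
  $\alpha$ is represented by a $d_0$-homomorphism on $I^k$ which is $0$ on the
  boundary and has dilatation at most $K^{1+}$.}

  Placing representatives side by side, we may assume that $\alpha=c\alpha_0$,
  where $\alpha_0 \in \pi_k(Y_0)$ is a fixed class of a single weight $w$ and
  $0 \leq c \leq CK^w$.  If $w=k$, multiply $\alpha$ by a bump $k$-form.  If
  $w>k$, then $\alpha_0$ has zero rational Hurewicz image, since $H^k(Y_0;\QQ)$
  has weight $k$.  After replacing $\alpha_0$ by a multiple, Whitehead's exact
  sequence lets us represent it by a Lipschitz map
  $g:(I^k,\partial I^k) \to (Y_0^{(k-1)},*)$.  On $Y_0^{(k-1)}$, the homomorphism
  $m_{Y_0}\rho_{c^{1/w}}$, extended by zero on $U$, has weighted norm $O(K)$.  By
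  the inductive hypothesis with $t=0$, it is homotopic to one of dilatation at
  most $K^{1+}$.  The pullback of the latter along $g$ represents $c\alpha_0$.

  \smallskip
  Now let $\ph$ be given on $I^k$.  Lemma \ref{lem:perturb}, with a vertex as the
  retract, gives a $d_0$-homomorphism $\psi$ within $C(K)t$ of $\ph$.  For small
  $t$ we have $\Wt(\psi) \leq 2K$ and $\Dil(\psi|_{\partial I^k}) \leq 2K$.  By
  (i), $\psi|_{\partial I^k}$ has an extension $\psi'$ of dilatation at most
  $K^{1+}$.  Together, $\psi$ and $\psi'$ form a homomorphism on $S^k$ of weighted
  norm at most $K^{1+}$.  Rescaling it by $\rho$ to have weighted norm $1$, we see
  that the weight $w$ component of its class has norm at most $(K^{1+})^w$.  By
  (ii), we can therefore change $\psi'$ in the interior so that it is homotopic
  to $\psi$ rel boundary and still has dilatation at most $K^{1+}$.

  Then $\psi$, $\psi'$ and the constant homotopy form a nullhomotopic
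  homomorphism on $\partial(I^k \times I)$.  Rescale it by $\rho$ to have
  weighted norm at most $1$, fill it using (i) with $K=1$, and scale back.  We
  get a homotopy $\Psi$ rel boundary from $\psi$ to $\psi'$ with
  $\Wt(\Psi) \leq K^{1+}$.

  Finally, $\ph$ and the constant homotopy define a $D_t$-homomorphism on $\Pi$.
  Lemma \ref{lem:perturb} extends it to one on $I^k \times I$ which is within
  $C(K,\delta)t$ of $\Psi$.  For small $t$ this is the required homotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compress}]
  Apply Lemma \ref{lem:step} with $k=m$ and $\delta=\epsi/2$.  Fix $K \geq 2$ so
  large that there is an integer $K' \geq K$ with
  $CK^{1+\delta} \leq K' \leq K^{1+\epsi}$, and take the corresponding $t_0$.  Let
  $X_i$ be the subdivision of $X$ into cubes of side $(K')^{-i}$, rescaled so
  that these are unit cubes.  Starting with $\ph_0=\ph$, we construct
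  homomorphisms $\ph_i \simeq \ph$ rel $A$ whose weighted norm on $X_i$ is at
  most $L/K^i$.

  Suppose that $\ph_i$ is given and that $\lambda=K^{i+1}/L \leq t_0$.  Then
  $\ph_i\rho_\lambda$ is a $D_\lambda$-homomorphism on $X_i$ of weighted norm at
  most $K$.  On $A$, in the metric of $X_i$,
  \[\|\ph_i\rho_\lambda(v)\| \leq \lambda^{w(v)}\bigl(L/(K')^i\bigr)^{\deg v}
  \leq K^{\deg v}.\]
  The lemma deforms it rel $A$ to some $\psi$ of dilatation at most $K'$.  On
  $X_{i+1}$ all the forms $\psi(v)$ have norm at most $1$, so we may take
  $\ph_{i+1}=\psi\rho_{1/\lambda}$.

  The process stops at an $i$ with $K^i \leq L$ and $L/K^i \leq K/t_0$.  Then
  $\ph_i$ has bounded dilatation on $X_i$.  Its dilatation on $X$ is therefore
  $O((K')^i)=O(L^{1+\epsi})$.
\end{proof}

\section{Proof of the upper bound}

Let $(\Lambda W,D)$ be the Halperin--Stasheff model of $Y$.  Split it as
$\cM \otimes \Lambda(U \oplus DU)$, where $\cM=\Lambda V$ is the minimal model,
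and extend $m_Y$ by zero on $U$.  Each generator in $W$ either has weight equal
to its degree, or has a nonzero decomposable image under $d_0$.  By induction on
the degree,
\begin{equation} \label{eq:naive}
  \text{every element of $\Lambda W$ of degree $j \geq 2$ has weight at most
    $2j-2$.}
\end{equation}

Let $f:X \to Y$ be nullhomotopic and $L$-Lipschitz, where we may assume that $L$
is large.  Put $T=\lceil L^{n-3} \rceil$.  Our goal is an algebraic nullhomotopy
of weighted norm $O(L)$ on a cylinder of length about $T$.  Constants may depend
on $X$, $Y$ and the element of $\Lambda W$ being evaluated.

Let $\bar\ph$ be the straightening of $f^*m_Y$ with respect to the generators
$W$.  Since $D$ does not increase weight, \eqref{eq:flow} and
\eqref{eq:straight} show that the straightening homotopy has weighted norm
$O(L)$.

\begin{lem} \label{lem:path}
  There is a Lipschitz path $(\ph_s)_{s \in I}$ of nullhomotopic homomorphisms
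  from $\bar\ph$ to $0$, sending $W$ into a fixed finite-dimensional space of
  forms, such that for all generators $v \in W$,
  \[\|\ph_s(v)\|_\flat+\|\partial_s\ph_s(v)\|_\flat \leq CL^{w(v)}.\]
\end{lem}
\begin{proof}
  We can join $\bar\ph$ to $0$ through nullhomotopic homomorphisms by using
  $(1-u)\bar\ph$ on $U$, and on $\cM$ the slices of the straightening homotopy of
  $\bar\ph|_\cM$.  This path ends at $0$ by Lemma \ref{lem:loop}(b).  It is
  polynomial in $(u,\bar\ph)$, and $\bar\ph$ ranges over a finite-dimensional
  space.  So the path sends $W$ into a finite-dimensional space $F$ of forms
  which does not depend on $f$.

  By Lemma \ref{lem:loop}(b), the nullhomotopic homomorphisms sending $W$ into
  $F$ form a real algebraic set.  Its component $\cZ$ containing $0$ also
  contains $\bar\ph$.  Fix a Euclidean norm on $F$ and consider the continuous
  semialgebraic function $\mu(\ph)=\max_v|\ph(v)|^{1/w(v)}$ on $\cZ$.  By Hardt's
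  theorem \cite{Har}, $\mu$ is a trivial fibration over some ray $[R_0,\infty)$.
  For $R \geq R_0$, the set $\cZ_R=\{\mu \leq R\}$ is therefore a retract of
  $\cZ$, and so it is connected.

  The rescaled sets $\cZ_R\rho_{1/R}$ are connected, lie in a fixed ball, and are
  semialgebraic of uniformly bounded complexity.  Any two points of such a set
  are joined within it by a path of uniformly bounded length
  \cite[Chapter 4]{YC}.  Choose $R=O(L)$ with $\bar\ph \in \cZ_R$, run along such
  a path at constant speed, and scale back.
\end{proof}

A path of homomorphisms is not yet a homotopy, because it has no
$ds$-components.  These determine the width.

\begin{lem} \label{lem:ds}
  There is a homotopy $\Psi(v)=\ph_s(v)+ds \wedge \zeta_s(v)$ such that
  $\|\zeta_s(v)\| \leq CTL^{w(v)}$ for all generators $v \in W$.
\end{lem}
\begin{proof}
  For $x \in U$, let $\Psi(x)=\ph_s(x)$, viewed as a form on $X \times I$.  On
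  $\cM$, let $\eta_s$ be the forms \eqref{eq:straight} which straighten
  $\ph_s|_\cM$ to $0$.  View them as forms on $X \times I$ and apply
  \eqref{eq:flow} on that space, with initial value $0$ and $du$-components
  $-\eta_s$.  Let $\Psi|_\cM$ be the endpoint.  On each slice we are running the
  straightening homotopy backwards, so $\Psi$ restricts to $\ph_s$.  We then
  redefine $\Psi$ to be zero on $V^{n+1}$.  This is allowed because $\cM$ is
  minimal and $\dim(X \times I)=n+1$.

  By \eqref{eq:naive}, $\ph_s(a)$ and $\partial_s\ph_s(a)$ have flat norm
  $O(L^{2j-2})$ when $\deg a=j$.  For a product of at least two factors, of total
  degree $j+1$, these exponents add up to at most $2j-2$.  Induction on the
  degree in \eqref{eq:flow} and \eqref{eq:straight} therefore gives the same
  bound for $\eta_s(v)$, $\partial_s\eta_s(v)$ and $\Psi(v)$, where $v \in V^j$.
  Since $\Psi$ kills $V^{n+1} \oplus U^{n+1}$, it follows that for
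  $a \in \Lambda W$,
  \begin{equation} \label{eq:crude}
    \|\Psi(a)\|_\flat \leq
    \begin{cases}
      CL^{2j-2} & \text{if } 2 \leq \deg a=j \leq n, \\
      CL^{2n-2} & \text{if } \deg a=n+1.
    \end{cases}
  \end{equation}
  In every degree $j \neq n$, the right side is at most $CTL^j$.  This proves the
  lemma for generators of those degrees.

  Let $P \subset W^n$ consist of the linear parts of elements of $DW^{n-1}$.  An
  element $v \in P$ differs from some $Dx$ by a decomposable element, so
  \eqref{eq:crude} gives $\|\Psi(v)\| \leq CL^{2n-4} \leq CTL^n$.  Choose
  generators spanning a complement $P'$ of $P$ in $W^n$, greedily in order of
  increasing weight.  Every generator $v \in W^n$ is then the sum of an element
  of $P$ and an element of $P'$ of weight at most $w(v)$.  So it remains to treat
  the generators $v \in P'$.

  Write $\zeta_s(a)$ for the $ds$-component of $\Psi(a)$.  Then
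  \[d\zeta_s(v)=\partial_s\ph_s(v)-\zeta_s(Dv).\]
  No generator of degree $n$ occurs in $Dv$, so the right side has norm at most
  $CTL^{w(v)}$.  Replace $\zeta_s(v)$ by $h\,d\zeta_s(v)$, which satisfies the
  same bound.  This does not change $d\Psi(v)$.  With respect to the splitting
  $W^n=P \oplus P'$, no element of $P'$ occurs in $DW^{\leq n}$.  Thus $\Psi$
  remains a homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
  Stretch $\Psi$ over $X \times [0,T]$ and precede it by the straightening
  homotopy.  We get a nullhomotopy $\Theta$ of $f^*m_Y$ on $X \times [0,T+1]$ of
  weighted norm $O(L)$.

  We must still put $\Theta$ in the class of a genuine nullhomotopy.  Choose any
  Lipschitz nullhomotopy of $f$.  It differs from $\Theta|_\cM$ by an element $g$
  of the group $\Gamma$ of homotopies from $0$ to $0$, taken up to homotopy rel
  ends.  By Lemma \ref{lem:loop}(a), elements of $\Gamma$ have coordinates
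  $a_j \in \Hom(V^j,H^{j-1}(X;\RR))$.  On the subgroup $\Gamma_j$ where the
  earlier coordinates vanish, $a_j$ is additive.  The nilpotent group
  $[X,\Omega Y_\QQ]$ is the rationalization of $[X,\Omega Y]$
  \cite[Chapter II]{HMR}, so each of its elements has a power which comes from a
  genuine loop.  Hence the values of $a_j$ on genuine elements of $\Gamma_j$
  contain a full lattice.

  Reducing the coordinates modulo these lattices one at a time, we can write
  $g=\gamma\beta_{n+1}\cdots\beta_2$, where $\gamma$ is genuine and each $\beta_j$
  has bounded coordinates.  Append the inverse of $\beta_{n+1}\cdots\beta_2$,
  extended by zero on $U$, to $\Theta$.  The result is a homomorphism on
  $X \times [0,T+2]$ of weighted norm $O(L)$.  On $\cM$ it is homotopic rel ends
  to the pullback of $m_Y$ along a genuine nullhomotopy of $f$.

  Its dilatation on the ends is $O(L)$.  Theorems \ref{thm:compress} and
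  \ref{thm:shadow}, whose constants do not depend on $T$, now give a
  $CL^{1+\epsi}$-Lipschitz nullhomotopy $X \times [0,T+2] \to Y$ of $f$.
  Reparametrized over $I$, it has thickness $O(L^{1+\epsi})$ and width
  $O(L^{n-2+\epsi})$.
\end{proof}

\section{Periodicity in three stages}

In this section, algebras are associative DGAs over $\QQ$, not necessarily
unital.  We allow degrees in $\frac13\ZZ$; the differential has degree $1$, and
an element of degree $j$ has the parity of $3j$.  We write $T^+(U)$ for the free
nonunital algebra on $U$, and $\cA_\natural$ for the quotient of $\cA$ by the span
of the graded commutators.

\subsection{Cyclic homology}
Our reference is \cite{Lod}.  A Hochschild chain $a_0 \otimes \cdots \otimes a_p$
has \emph{length} $p$, \emph{internal degree} $\sum\deg a_i$, and degree
$\sum\deg a_i-p$.  The total differential $\partial$ is the sum of the internal
differential and the operator $b$ which multiplies neighboring letters.  Total
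complexes are formed with direct sums.  Connes' complex $C^\lambda(\cA)$ is the
quotient by signed rotations, and its cohomology is the cyclic homology
$HC(\cA)$.  We grade it cohomologically, so the periodicity operator $S$ has
degree $2$.  Quasi-isomorphisms induce isomorphisms on $HC$.  We use three
further standard facts.
\begin{enumerate}[label=(C\arabic*),leftmargin=3em]
\item If a class is represented in $C^\lambda(\cA)$ in lengths $\leq p$, then its
  image under $S$ is represented in lengths $\leq p-2$.  Indeed, the cocycle
  lifts to the cyclic bicomplex with lengths $\leq p-c$ in column $c$, and $S$
  deletes the first two columns.
\item If $\cA$ has an additional grading, respected by the product and the
  differential, then $S$ vanishes on the summands of $HC(\cA)$ where this grading
  is nonzero.  This is Goodwillie's theorem \cite{Goo}.
\item For a free graded algebra $\cA$, the complex $(C^\lambda(\cA),b)$ is a
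  resolution of $\cA_\natural$.  In particular, if a DGA is free on generators of
  degree $\geq 2$, then $HC(\cA)=H(\cA_\natural)$.
\end{enumerate}

The goal of the section is the following statement.

\begin{prop} \label{prop:cyclic}
  Let $i \geq 1$ and $j \geq 78i+55$ be integers.  There is a finitely generated
  algebra $\cB=T^+(U_1 \oplus U_2 \oplus U_3)$, with generators in integer degrees
  $\geq 2$ and
  \begin{equation} \label{eq:three}
    dU_1=0, \qquad dU_2 \subset T^{\geq 2}(U_1), \qquad
    dU_3 \subset U_2+T^{\geq 2}(U_1 \oplus U_2),
  \end{equation}
  and a class $\beta \in HC(\cB)$ of degree $j$ which lies in the image of $S$ and
  satisfies $S^i\beta \neq 0$.
\end{prop}

We fix the notation
\[J=4i+2, \qquad j_0=j-6i-4 \geq 18J+15, \qquad N=3(j_0+2J).\]
We first find a class which survives $S^J$ in an algebra with no connectivity.
We then make the algebra simply connected, and finally cut it down to three
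stages.

\subsection{A class with short representatives}
Let $\cE$ be the unital algebra with generators $\theta$ and $\eta$, of degrees
$\frac13$ and $-\frac13$, subject to
\[\eta^2=0, \qquad \theta\eta+\eta\theta=1, \qquad d\theta=0, \qquad
d\eta=\theta^2.\]
This is the endomorphism algebra of the matrix factorization $x \cdot x^2$ of
$x^3$.  Its Hochschild homology is well known \cite{Dyc}, but we need to keep
track of lengths.  The element $\theta^2$ is central, and the elements $\theta^p$
and $\theta^p\eta$ form a basis.  Since $d(\theta^p\eta)=\pm\theta^{p+2}$, the
cohomology of $\cE$ is the exterior algebra on $\theta$.  Put
$\cC=\cE^{\otimes N}$.

\begin{lem} \label{lem:seed}
  There is a class $\gamma \in HC(\cC)$ of degree $j_0$, represented in lengths
  $\leq 3J$, such that $S^J\gamma \neq 0$.
\end{lem}
\begin{proof}
  Transfer the structure of $\cE$ to a strictly unital $A_\infty$ structure on its
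  cohomology; see for example \cite{LV}.  Then
  \[m_3(\theta,\theta,\theta)=\pm(\theta\eta+\eta\theta)=\pm1,\]
  and the higher operations vanish for degree reasons.  The normalized Hochschild
  complex has basis $x_p=1 \otimes \theta^{\otimes p}$ and
  $y_p=\theta^{\otimes(p+1)}$, for $p \geq 0$.  The product contributes nothing to
  its differential, as for any exterior algebra on one odd generator.  The
  operation $m_3$ contributes
  \[y_p \mapsto \pm3x_{p-2} \qquad (p \geq 2).\]
  The three terms come from the consecutive triples containing the zeroth
  letter.  They have the same sign because the suspension of $\theta$ is even.
  Thus the spectral sequence of the length filtration degenerates at $E_3$, where
  only the odd classes $y_0$ and $y_1$ remain.

  The shuffle product adds lengths and induces the K\"unneth isomorphism on $E_2$.
  So the spectral sequence for $\cC$ also degenerates at $E_3$.  This has three
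  consequences.  The Hochschild homology $HH(\cC)$ is concentrated in the parity
  of $N$.  The length zero cocycle $c_0=\theta \otimes \cdots \otimes \theta \in
  \cC$ is nonzero in $HH(\cC)$.  Finally, every Hochschild coboundary of length
  $\leq p$ is the coboundary of a chain of length $\leq p+2$.

  Let $B$ be Connes' operator, which raises length by one and reverses parity.
  We choose chains $c_r$ of length $\leq 3r$ with $\partial c_{r+1}=-Bc_r$.  This
  is possible because, by induction, $Bc_r$ is a cocycle of length $\leq 3r+1$ in
  the parity where $HH(\cC)$ vanishes.  The sequence $(c_J,\ldots,c_0)$ is a
  cocycle in the $(\partial,B)$ complex.  Its class $\gamma$ has degree
  $N/3-2J=j_0$, is represented in $C^\lambda(\cC)$ by $c_J$, and satisfies
  $S^J\gamma=[c_0]$.  By parity, the spectral sequence from Hochschild to cyclic
  homology degenerates.  So $HH(\cC) \to HC(\cC)$ is injective, and
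  $S^J\gamma \neq 0$.
\end{proof}

\subsection{Making the degrees positive}
The chains representing $\gamma$ have large internal degree compared to their
length.  We spread this degree among their letters by using graded matrices.

Let $e_{rs}$, for $r,s \in \ZZ$, be matrix units of degree $\frac23(r-s)$.  They
are even, so they introduce no signs.  Let $\tilde\cC$ be the algebra spanned by
those products $ae_{rs}$, with $a \in \cC$ homogeneous, whose degree is an integer.
A \emph{closed path} is a chain
\[a_0e_{r_0r_1} \otimes a_1e_{r_1r_2} \otimes \cdots \otimes a_pe_{r_pr_0}.\]
The generalized trace $\tau$ sends it to $a_0 \otimes \cdots \otimes a_p$, and
sends chains whose indices do not match up to zero.  The induced map
$HC(\tilde\cC) \to HC(\cC)$ preserves degrees and commutes with $S$.

Define a subalgebra $\cP \subset \tilde\cC$ as follows.  It uses only even indices
$r$ and $s$.  In each such matrix entry it contains everything of degree $>4$,
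and a complement to the coboundaries in degree $4$.  Then $H(\cP)$ has a basis
consisting of the elements $ae_{rs}$ of integer degree $\geq 4$, where $r$ and $s$
are even and $a$ is a monomial in the exterior algebra $H(\cC)$.

\begin{lem} \label{lem:positive}
  There is a class $\gamma' \in HC(\cP)$, represented in lengths $\leq 3J$, with
  $\tau\gamma'=\gamma$.
\end{lem}
\begin{proof}
  Let $Z \subset C^\lambda(\cP)$ be the subcomplex spanned by closed paths.  Let
  $\hat Z$ be the analogous complex of closed paths with indices in $2\ZZ/6\ZZ$.
  In $\hat Z$ we require $\deg a+\frac23(r-s) \in \ZZ$ for each letter, but impose
  no lower bound.  The trace factors as $Z \to \hat Z \to C^\lambda(\cC)$.  Every
  homogeneous word of integer degree has exactly three lifts to $\hat Z$, and
  averaging them is a chain map.  So $\gamma$ lifts to a cocycle
  $\hat c \in \hat Z$ of length $\leq 3J$.

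  We claim that $Z \to \hat Z$ is an isomorphism on the $E_2$ page of the length
  spectral sequence, in length $p$ and internal degree $e$, whenever $e>7(p+2)$.
  The $E_1$ page consists of closed paths whose letters are monomials in $H(\cC)$,
  with differential $b$.  Fix $e$ and filter by the number $m$ of letters
  $ae_{rs}$ with $a \neq 1$.  We have $m \geq 1$ since $e>0$.  The pieces with
  $7m \geq e$ lie in lengths $\geq p+2$, so it is enough to treat those with
  $7m<e$.

  Each graded piece is obtained by taking $\ZZ/m$-coinvariants of a direct sum.
  The summands are indexed by the nonunit monomials $a_1,\ldots,a_m$ and the
  residues of their indices modulo $6$.  Within a summand, any number of unit
  letters may be inserted between consecutive $a_l$.  In $\hat Z$, the summand is
  a tensor product of $m$ copies of
  \[\QQ \xleftarrow{\ 0\ } \QQ \xleftarrow{\ \pm1\ } \QQ \xleftarrow{\ 0\ }
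  \cdots.\]
  Its homology is spanned by the word with no unit letters.

  To compute the summand of $Z$, identify each residue class modulo $6$ with the
  ordered set $\ZZ$.  The unit letters are then the nonidentity morphisms of the
  path category $\cS$ of the linear quiver with vertex set $\ZZ$.  In these
  coordinates, $a_le_{rs}$ has degree $\mu_l+4(r-s-g_l)$ for some integers $g_l$
  and $4 \leq \mu_l \leq 7$.  The allowed letters $a_le_{rs}$ therefore form the
  bimodule $\cS\langle g_l\rangle$ which is $\QQ$ when $r-s \geq g_l$ and zero
  otherwise.  The summand is the bar complex computing the cyclic derived tensor
  product of these bimodules.

  The bimodules are projective on each side, and
  $\cS\langle g\rangle \otimes_\cS \cS\langle g'\rangle=\cS\langle g+g'\rangle$.
  So the homology is $HH(\cS,\cS\langle G\rangle)$, where $G=\sum g_l$.  Adding up
  degrees around a loop gives $e=\sum\mu_l-4G$, and hence $G \leq -1$.  The
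  standard two-term complex for the Hochschild homology of a path category then
  has one generator for every vertex and every arrow: it is the cellular chain
  complex of $\RR$.  Thus the homology is again one-dimensional, spanned by any
  closed path with no unit letters.  This proves the claim.

  Filter the mapping cone of $Z \to \hat Z$ by length, counting lengths in $Z$ as
  one greater.  In degree $j_0$ and filtration $p \leq 3J$, the internal degree is
  $j_0+p>7(p+2)$, so the $E_2$ page of the cone vanishes there.  Removing leading
  terms one at a time, we can write $\hat c$ as the coboundary of an element of
  the cone of filtration $\leq 3J+1$.  Up to sign, its component in $Z$ is a
  cocycle of length $\leq 3J$ whose image is cohomologous to $\hat c$.
\end{proof}

\subsection{Cutting down to three stages}
\begin{proof}[Proof of Proposition \ref{prop:cyclic}]
  Let $\cR \to \cP$ be the cobar--bar resolution.  Thus
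  $\cR=T^+(\bigoplus_{p \geq 1}V_p)$, where $V_p$ is spanned by the symbols
  $[a_1|\cdots|a_p]$ with entries in $\cP$, of degree $\sum\deg a_l-p+1$.  The
  differential has three kinds of terms: it differentiates an entry, multiplies
  two adjacent entries, or splits a symbol in two.  The map to $\cP$ sends $[a]$
  to $a$ and longer symbols to zero.

  Filter $\cR$ by the total number of entries, and place $\cP$ in filtration $1$.
  The splitting differential is acyclic when there are at least two entries, so
  the map is a quasi-isomorphism on associated graded algebras.  Hence
  $C^\lambda(\cR) \to C^\lambda(\cP)$ is a filtered quasi-isomorphism.  It follows
  that $\gamma'$ lifts to a class $\gamma'' \in HC(\cR)$ represented by chains
  with at most $3J+1=12i+7$ entries in total.

  Now filter $\cR$ differently, giving $V_p$ the level $\lfloor p/4 \rfloor$ and
  extending additively.  The differential does not increase the level, and the
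  subalgebra of level zero is $\cR'=T^+(V_1 \oplus V_2 \oplus V_3)$.  By (C2), $S$
  vanishes on the homology of each graded piece of the cyclic bicomplex of
  positive level.  So if a class comes from level $\leq r$, with $r \geq 1$, then
  its image under $S$ comes from level $\leq r-1$.  The class $\gamma''$ comes
  from level $\leq 3i+1$.  Therefore $S^{3i+1}\gamma''$ is the image of a class
  $\beta_0 \in HC(\cR')$.  Under $\cR' \to \tilde\cC$ and the trace,
  \begin{equation} \label{eq:survive}
    S^{i+1}\beta_0 \longmapsto S^{4i+2}\gamma=S^J\gamma \neq 0.
  \end{equation}

  It remains to arrange \eqref{eq:three}.  Split each $V_p$, with respect to the
  internal differential alone, into a space $U_p$ of cohomology representatives, a
  complement $K_p$ of the cocycles, and the coboundaries.  Then $\cR'$ is freely
  generated by the spaces $U_p$, $K_p$ and $dK_p$.  Its quotient by the ideal
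  generated by the $K_p$ and $dK_p$ is an algebra
  \[\cB_0=T^+(U_1 \oplus U_2 \oplus U_3), \qquad dU_p \subset T^+(U_{<p}).\]
  The quotient map is a quasi-isomorphism.  To see this, filter by giving $V_p$
  the level $3^p$, which leaves only the internal differential.  Since the
  differential of $\cB_0$ is triangular, the quotient map has a DGA section.  We
  use it to regard $\beta_0$ as a class of $\cB_0$, and to map $\cB_0$ to $\cP$.

  Every cocycle $x \in \cP$ is a product of two cocycles of degree $\geq 2$ in
  $\tilde\cC$:
  \[x=\Bigl(\sum_r e_{r,r-3}\Bigr)\cdot\Bigl(\sum_r e_{r-3,r}\,x\Bigr),\]
  where $r$ runs over the nonzero rows of $x$.  So we may replace each basis
  element of $U_1$ by a product of two new closed generators of degree $\geq 2$,
  and the map to $\tilde\cC$ extends over the resulting algebra.  This algebra
  satisfies \eqref{eq:three}.  A finite set of its generators, closed under taking
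  those which occur in differentials, generates a sub-DGA $\cB$ carrying a
  representative of $\beta_0$.  Put $\beta=S\beta_0$.  It has degree
  $j_0+2(3i+2)=j$, and $S^i\beta \neq 0$ by \eqref{eq:survive}.
\end{proof}

\section{Proof of the lower bound}

\subsection{Generic matrices}
From now on all degrees are integers, and $N$ denotes the size of a matrix.  Let
$\cA=T^+(G)$ be a DGA with generators in degrees $\geq 2$.  Let
$M(\cA)=\Lambda(G \otimes \Mat_N)$ be the free graded commutative algebra on the
entries of one $N \times N$ matrix for each generator.  Its differential is
determined by requiring that the tautological map $\cA \to \Mat_N(M(\cA))$ be a
DGA map.  This construction is functorial.  Matrix entries and traces give chain
maps
\[\cA \otimes \Mat_N \to M(\cA), \qquad \tr:\cA_\natural \to M(\cA).\]

Let $\cT_p \subset \Mat_N^{\otimes p}$ be the space of tensors killed by every
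contraction of a row index with a column index.  For a complex $A$, put
\[\cH(A)=\bigoplus_{p \geq 0}(A^{\otimes p} \otimes \cT_p)_{\Sigma_p}.\]
This functor commutes with cohomology.  The next lemma is a form of the classical
decomposition of tensors into traceless parts; compare \cite{Wey,Goo2}.

\begin{lem} \label{lem:traceless}
  In any fixed range of degrees, for $N$ large enough, multiplication gives an
  isomorphism of complexes $\cH(\cA) \otimes \Lambda(\cA_\natural) \to M(\cA)$.
\end{lem}
\begin{proof}
  Let $\mu$ be a partial matching between the $p$ row indices and the $p$ column
  indices of $\Mat_N^{\otimes p}$.  Let $\cT_\mu$ consist of the products of
  Kronecker deltas along $\mu$ with a traceless tensor in the remaining indices.
  We claim that $\Mat_N^{\otimes p}=\bigoplus_\mu\cT_\mu$ when $N$ is large compared
  to $p$.

  Inserting a delta is adjoint to contracting, so these spaces span, by induction
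  on $p$.  To compute the inner product of elements of $\cT_\mu$ and $\cT_{\mu'}$,
  superimpose the two matchings.  If $|\mu|<|\mu'|$, then some path joins a row
  index and a column index which are both unmatched in $\mu$.  It contracts a
  traceless tensor, so the inner product is zero.  If $|\mu|=|\mu'|$ but
  $\mu \neq \mu'$, then there are fewer than $|\mu|$ closed loops, each
  contributing a factor of $N$.  So unit vectors in the two spaces have inner
  product at most $1/N$ in absolute value.  The sum is therefore direct for large
  $N$.

  Now tensor with $G^{\otimes p}$ and take $\Sigma_p$-coinvariants.  A partial
  matching arranges the $p$ letters into paths and cycles.  The paths are words in
  $\cA$, with a traceless tensor on their free ends, and the cycles are words in
  $\cA_\natural$.  Only boundedly many $p$ occur in a fixed range of degrees.
\end{proof}

\begin{prop} \label{prop:model}
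  Let $i \geq 1$ and $n \geq 78i+54$.  There are a finitely generated minimal
  algebra $\cM$ of depth at most $3$, a weighted algebra $(\Lambda W,D)$ which is
  pure through degree $n+3$, and DGA maps
  \[\cM \xrightarrow{\ \iota\ } (\Lambda W,D) \xrightarrow{\ \alpha\ }
  H^*(S^n;\QQ)\]
  with the following properties.
  \begin{enumerate}[label=(\alph*),leftmargin=2em]
  \item We have $\alpha\iota=0$, and $\alpha$ kills all generators of weight at
    most $n+2i$.
  \item There are a decomposable cocycle $Q \in \cM^{n+1}$ and an element
    $\sigma \in (\Lambda W)^n$ such that $D\sigma=\iota Q$ and $\alpha(\sigma)$ is
    the fundamental class.
  \end{enumerate}
\end{prop}
\begin{proof}
  Take $\cB$ and $\beta$ from Proposition \ref{prop:cyclic} with $j=n+1$, and take
  $N$ large.

  \emph{The minimal algebra.}  By (C3), $\beta$ is represented by a cocycle
  $c \in \cB_\natural$.  The quotient $\cB/\cB^2$ by all products has zero
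  multiplication, so $S$ vanishes on its cyclic homology by (C2).  Since $\beta$
  is in the image of $S$, the linear part of $c$ is a coboundary in this quotient.
  After subtracting a coboundary from $c$, we may assume that $c$ has no linear
  part.  Then $\tr c$ is decomposable.

  Write $M(\cB)=\Lambda(Z_1 \oplus Z_2 \oplus Z_3)$, where
  $Z_p=U_p \otimes \Mat_N$.  By \eqref{eq:three}, the only linear part of the
  differential is a map $Z_3 \to Z_2$.  Let $Z_3'$ be its kernel, $K$ a complement
  to $Z_3'$, and $Z_2'$ a complement to its image.  The quotient
  \[\cM=M(\cB)/(K,dK)=\Lambda(Z_1 \oplus Z_2' \oplus Z_3')\]
  is the minimal model of $M(\cB)$.  Since $dK \subset \Lambda(Z_1 \oplus Z_2)$,
  the image of $\Lambda(Z_1 \oplus Z_2)$ in $\cM$ is $\Lambda(Z_1 \oplus Z_2')$.
  So $\cM$ has depth at most $3$.  Let $Q$ be the image of $\tr c$.  Choose a DGA
  section $\cM \to M(\cB)$; it sends $Q$ to a cocycle cohomologous to $\tr c$.

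  \emph{The weighted algebra.}  Transfer the structure of $\cB$ to an $A_\infty$
  structure $(m_r)_{r \geq 2}$ on $H(\cB)$, and let $(\cA,D)$ be its cobar--bar
  construction \cite{LV}.  This algebra is free on symbols $[h_1|\cdots|h_p]$ with
  $h_l \in H(\cB)$, and it is quasi-isomorphic to $\cB$.  Since $\cB$ is free with
  triangular differential, there is a quasi-isomorphism $\cB \to \cA$.  We use it
  to regard $c$ as an element of $\cA_\natural$.

  Give $[h_1|\cdots|h_p]$ lower degree $\ell=p-1$ and weight $\deg+\ell$.  The
  splitting and $m_2$ terms of $D$ preserve weight, and the $m_r$ terms lower it
  by $r-2$.  Thus $(\cA,d_0)$ is the cobar--bar resolution of the algebra
  $H(\cB)$, and its cohomology lies in lower degree $0$.

  For $a \in \cA_\natural$ of degree $\geq 3$, adjoin to $M(\cA)$ a generator $sa$,
  depending linearly on $a$, with
  \[\deg sa=\deg a-1, \qquad w(sa)=w(a), \qquad D(sa)=\tr a-s(Da).\]
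  The result is a weighted algebra $(\Lambda W,D)$.  By Lemma \ref{lem:traceless},
  through degree $n+4$ there is an isomorphism of complexes
  \[(\Lambda W,d_0) \cong \cH(\cA) \otimes \Lambda(\cA_\natural^{\deg=2}) \otimes
  \Lambda(\cA_\natural^{\deg \geq 3} \oplus s\cA_\natural^{\deg \geq 3}).\]
  The last factor has cohomology $\QQ$.  The middle factor has zero differential
  and lower degree $0$.  The first factor has cohomology $\cH(H(\cA,d_0))$, which
  also has lower degree $0$.  So $\Lambda W$ is pure through degree $n+3$.  Let
  $\iota$ be the composition $\cM \to M(\cB) \to M(\cA) \subset \Lambda W$.

  \emph{The functional.}  We claim that $c$ is not cohomologous in $\cA_\natural$
  to a cocycle of lower degree $<2i$.  Suppose it were, and lift that cocycle to
  $c_0 \in \cA$ of lower degree $<2i$.  The operator $b$ preserves lower degree,
  while $D$ decreases it.  By (C3), we can therefore complete $c_0$ to a cocycle
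  $c_0+c_1+\cdots$ of $C^\lambda(\cA)$ in which $c_r$ has length $r$ and lower
  degree $<2i-r$.  This cocycle has length $<2i$.  Then (C1) gives $S^i\beta=0$, a
  contradiction.

  So there is a linear functional $\chi$ on the degree $n+1$ part of
  $\cA_\natural$ which kills coboundaries and elements of lower degree $<2i$, and
  has $\chi(c)=1$.  For $\deg a=n+1$, let $\alpha(sa)$ be $\chi(a)$ times the
  fundamental class, and let $\alpha$ kill all other generators.  This is a DGA
  map since $\chi D=0$, and it satisfies (a) since $w(sa)=n+1+\ell(a)$.  Finally,
  $\iota Q=\tr c+Dy$ for some $y \in M(\cA)$, and $\sigma=sc+y$ satisfies (b).
\end{proof}

\subsection{Maps with no short nullhomotopies}
As in \cite[\S7.1]{CMW}, we finish by finding a form whose integral over every
nullhomotopy is large.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
  Put $i=\lceil k/2 \rceil$.  Then $78i+54 \leq n$, so Proposition
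  \ref{prop:model} applies.  Realize $\cM$ by a simply connected complex of finite
  type, and let $Y$ be a finite simplicial complex homotopy equivalent to a high
  skeleton of it.  Then $\cM$ is the minimal model of $Y$ through degree $n+3$.  In
  particular, $Y$ has depth at most $3$ through dimension $n$.

  Identify $S^n$ with $\partial I^{n+1}$ and represent its fundamental class by a
  form of integral $1$.  For large $R$, define a homomorphism $\ph$ on $S^n$ by
  $\ph(v)=R^{n+2i+1}\alpha(v)$ on generators.  By Proposition \ref{prop:model},
  \[\Wt(\ph)=O(R), \qquad \ph\iota=0, \qquad \int_{S^n}\ph(\sigma)=R^{n+2i+1}.\]
  Fix $\epsi>0$ with $(1+\epsi)(n+2i)<n+2i+1$.  Theorem \ref{thm:compress} gives a
  homotopy $\Theta$ from $\ph$ to a homomorphism $\ph'$ of dilatation
  $O(R^{1+\epsi})$.  Since $\ph'\iota$ is nullhomotopic, we can apply Theorem
  \ref{thm:shadow} to it and a constant map.  We obtain a nullhomotopic
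  $L$-Lipschitz map $f:S^n \to Y$, where $L=CR^{1+\epsi}$, and a homotopy $\Phi$
  from $\ph'\iota$ to $f^*m_Y$ of dilatation $O(L)$.  Every large $L$ arises in
  this way.

  Let $F$ be any Lipschitz nullhomotopy of $f$.  The concatenation of
  $\Theta\iota$, $\Phi$ and $F^*m_Y$ is a homotopy from $0$ to $0$.  Since $Q$ is
  decomposable, Lemma \ref{lem:loop}(a) gives
  \[\int_{S^n \times I}\Theta(\iota Q)+\int_{S^n \times I}\Phi(Q)
  +\int_{S^n \times I}F^*m_Y(Q)=0.\]
  The second term is $O(L^{n+1})$.  Since $\iota Q=D\sigma$, Stokes' theorem shows
  that the first term is, up to sign,
  \[\int_{S^n}\ph(\sigma)-\int_{S^n}\ph'(\sigma)=R^{n+2i+1}+O(L^n).\]
  By the choice of $\epsi$, we have $L^{n+1} \leq L^{n+2i}=o(R^{n+2i+1})$.  So for
  large $L$, the third term has absolute value at least
  $L^{n+2i} \geq L^{n+k}$.  On the other hand, $m_Y(Q)$ is a fixed bounded
  $(n+1)$-form, so this absolute value is at most $C\thk(F)^n\wid(F)$.
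\end{proof}

To disprove the conjecture for a given $q \geq 3$, take $k>q$ in Theorem
\ref{thm:lower}.  Let $Y'$ be a finite complex with minimal model
$\Lambda(x,y_1,\ldots,y_q)$, where $x$ and $y_1$ are closed of degree $3$ and
$dy_{r+1}=xy_r$.  The product $Y \times Y'$ has depth at most $q$ through
dimension $n$.  Its depth is exactly $q$, since it has a rationally nonzero
Whitehead product of $q$ classes in dimension $2q+1 \leq n$.  Projecting to $Y$
shows that maps into $Y \times \{*\}$ satisfy the same lower bound.

\end{document}
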